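\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{conj}{Conjecture}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
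\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}

\begin{document}

\title[On conjugacy separability of quaternionic hyperbolic lattices]{On the conjugacy separability of quaternionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no non-uniform lattice in $\Sp(n,1)$, $n\geq 2$, is conjugacy separable. Every such lattice has arbitrarily large sets of unipotent conjugacy classes which no finite quotient tells apart. The proof constructs a Galois action on the finite covers of a quaternionic hyperbolic manifold by glueing canonical models of Picard modular surfaces. It requires no information about the congruence kernel.

As an application, we disprove Zalesskii's conjecture that arithmetic groups without the congruence subgroup property are conjugacy separable.
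\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

A group $\Gamma$ is \emph{conjugacy separable} if two elements which are conjugate in every finite quotient of $\Gamma$, or equivalently in the profinite completion $\hat\Gamma$, are conjugate in $\Gamma$. This paper is concerned with the question of which arithmetic groups have this property.

We begin by recalling the expected answer. Let $G/\Q$ be a simply connected almost simple group with $G(\R)$ non-compact, and let $\Gamma\subset G(\Q)$ be an arithmetic subgroup. One says that $\Gamma$ has the \emph{congruence subgroup property} if the kernel of
\[
\hat\Gamma\to G(\A_f)
\]
is finite. This condition depends only on $G$. When it holds, conjugacy in $\hat\Gamma$ is essentially a local matter, and class numbers of centralisers obstruct conjugacy separability. The first example was $\SL_n(\Z)$ for $n\geq 3$, due to Stebe~\cite{Ste72}; see also~\cite[Chapter 8]{PR94}. At a conference in Banff in 2013, Zalesskii proposed that there is no other obstruction. The conjecture is recorded in the introduction of~\cite{CdRZ23}.

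\begin{conj}[Zalesskii]
An arithmetic group which fails the congruence subgroup property is conjugacy separable.
\end{conj}

We show that this is false. Our main result is the following.

\begin{theorem}\label{thm:A} (see Theorem~\ref{main})
Let $n\geq 2$ and let $\Gamma$ be a non-uniform lattice in $\Sp(n,1)$ or $\PSp(n,1)$. For every $N\geq 1$, there are $N$ unipotent elements of $\Gamma$ which are pairwise non-conjugate in $\Gamma$ and are all conjugate in $\hat\Gamma$. In particular, $\Gamma$ is not conjugacy separable.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The theorem applies to torsion-free lattices and to non-congruence lattices. Thus no subgroup of finite index in $\Gamma$ is conjugacy separable.
\item The evidence for the conjecture comes from real hyperbolic geometry. Conjugacy separability is known for Fuchsian groups~\cite{FR90}, for Bianchi groups~\cite{CZ10}, for fundamental groups of compact orientable $3$-manifolds~\cite{HWZ13}, and for standard arithmetic lattices in $\SO(n,1)$~\cite[Theorem 1.2]{CdRZ23}. As $\PSp(1,1)\simeq \SO(4,1)^\circ$, the last result shows that the assumption $n\geq 2$ is necessary.
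\item Theorem~\ref{thm:A} would follow in the classical way from the congruence subgroup property. The congruence subgroup problem in $\Sp(n,1)$ is a long-standing one, cf.~\cite[Remark 1.4]{MS26}, and we make no assumption about it.
\end{enumerate}
\end{remark}

Each lattice in Theorem~\ref{thm:A} is commensurable with an arithmetic subgroup of the unitary group of a Hermitian form over a definite quaternion algebra $B/\Q$. To obtain counterexamples to the conjecture, we must exhibit algebras $B$ for which the congruence subgroup property fails. We know of no published reference for this, so we include a proof.

\begin{theorem}\label{thm:B} (see Theorem~\ref{csp})
Let $n\geq 2$, let $B/\Q$ be a definite quaternion algebra of prime discriminant, and let $G$ be the unitary group of a Hermitian form of signature $(n,1)$ over $B$. Then every arithmetic subgroup of $G(\Q)$ fails the congruence subgroup property and is not conjugacy separable. Hence Zalesskii's conjecture is false.
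\end{theorem}

\noindent For example, one can take the group of $3\times 3$ matrices over the Hurwitz quaternions which preserve the form $|z_1|^2+|z_2|^2-|z_3|^2$.

\subsection{The method of proof}

Automorphisms of $\C$ act on the finite covers of an algebraic variety, and so produce isomorphisms between profinite completions. This was exploited for Shimura varieties by Milne--Suh~\cite{MS10}, and for ball quotients by Stover~\cite{Sto19}. A quaternionic hyperbolic manifold $X$ is not an algebraic variety. However, it contains many modular curves and Picard modular surfaces, and these lift to horizontal complex submanifolds of its twistor space, cf.~Carlson--Toledo~\cite{CT89}.

Our main observation is that, for $n\geq 2$, these subvarieties determine the finite covers of $X$. In Theorem~\ref{amalgam} we write $G(\Q)$ as an amalgam of a definite group and of unitary groups in two and three variables over an imaginary quadratic field $E\subset B$. As in Tits's lemma~\cite{Tit86} and its use in Phan theory~\cite{BS04}, the presentation comes from the simple connectedness of a geometry. It follows that a finite cover of $X$ is the same thing as a compatible system of finite covers of unitary Shimura varieties. Such a system can be conjugated by an automorphism of $\C$ over $E$, and this gives a Galois action on the finite covers of $X$ (Theorem~\ref{galois}).

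We then look at a cusp of one of the modular curves. The Galois action moves the loop around this cusp by an idele $e$ of $E$. The same curve also appears in the system with the opposite complex structure, because $E$ is conjugate to itself inside $B$ by complex conjugation. Computed in this second way, the Galois action moves the loop by $e^{-1}$. The two answers must agree in every finite cover, and the class group of $E$ distinguishes them in $\Gamma$. This proves Theorem~\ref{thm:A}.

For Theorem~\ref{thm:B}, let $p$ be the discriminant of $B$. An arithmetic subgroup of $G(\Q)$ acts on a power of a supersingular elliptic curve over $\bar\F_p$, and it preserves a non-trivial torsor under a line bundle of index one. Its action on the fibres of this torsor gives many homomorphisms from finite index subgroups to $\bar\F_p$. The idea of obtaining cohomology classes of arithmetic groups from equivariant coherent cohomology of abelian varieties is taken from Kings--Sprang~\cite{KS19}. We test our homomorphisms on unipotent elements at many cusps, as Serre did for Bianchi groups~\cite{Ser70}.

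\subsection{Notation}

We write $\A_f$ for the finite adeles of $\Q$, and $\A_{E,f}$ for those of a number field $E$. A bar denotes the main involution of a quaternion algebra or the conjugation of an imaginary quadratic field. For a $\Q$-vector space $W$ we put $W_\R=W\otimes_\Q\R$. Edge paths in a simplicial complex may repeat a vertex, and they are composed from left to right. Throughout the paper, $n\geq 2$.

\section{Quaternionic hyperbolic lattices and their unitary subgroups}

This section fixes the groups we work with and records the linear algebra needed later.

\subsection{Lattices and their finite covers}

\subsubsection{}\label{defG} Let $B$ be a definite quaternion algebra over $\Q$. Let $V$ be a right $B$-vector space with basis $\eps,\eps',w_1,\dots,w_{n-1}$. For $v=\eps x+\eps' y+\sum w_iz_i$, and similarly for $v'$, put
\[
h(v,v')=\bar x y'+\bar y x'+\sum_i \bar z_i z_i'.
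\]
Let $G/\Q$ be the unitary group of $h$. It is simply connected and absolutely almost simple, and $G(\R)\simeq\Sp(n,1)$. Every positive rational number is a reduced norm from $B$, so every Hermitian form of signature $(n,1)$ over $B$ is isometric to $h$.

Lattices in $\Sp(n,1)$ are arithmetic~\cite{Cor92,GS92}. By the classification of forms of type $C$, every non-uniform lattice is therefore commensurable with the arithmetic subgroups of $G(\Q)$, for some $B$ and some identification $G(\R)\simeq \Sp(n,1)$.

\subsubsection{}\label{defC} Fix a neat compact open subgroup $K\subset G(\A_f)$, and put
\[
\Gamma_K=G(\Q)\cap K,\qquad \Xi=G(\A_f)/K.
\]
Let $\xi_0\in\Xi$ be the trivial coset. Let $\cC$ be the category of $G(\Q)$-sets $\cY$ equipped with an equivariant map $\pi:\cY\to\Xi$ with finite fibres. Each $\xi\in\Xi$ gives a functor $F_\xi:\cY\mapsto \cY_\xi=\pi^{-1}(\xi)$ to finite sets.

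By strong approximation, $G(\Q)$ acts transitively on $\Xi$. Hence $F_{\xi_0}$ identifies $\cC$ with the category of finite $\Gamma_K$-sets, and
\begin{equation}\label{autF}
\Aut(F_{\xi_0})=\hat\Gamma_K .
\end{equation}

\subsection{A Hermitian form and a symplectic form}

\subsubsection{}\label{forms} Let $E\subset B$ be an imaginary quadratic field, and fix an embedding $E\subset\C$. Write $B=E\oplus jE$, where $jx=\bar xj$ for $x\in E$ and $j^2=b\in\Q_{<0}$. We view $V$ as an $E$-vector space of dimension $2n+2$, and $V_\R$ as a complex vector space. Until the end of \S\ref{sec:transv}, lines and subspaces are taken over $E$ or $\C$. Write
\[
h(v,w)=\langle v,w\rangle+j\,\omega(v,w),\qquad \langle v,w\rangle,\ \omega(v,w)\in E .
\]
Then $\langle\ ,\ \rangle$ is a Hermitian form of signature $(2n,2)$, and $\omega$ is an alternating $E$-bilinear form. We denote the corresponding orthogonal complements of a subspace $W$ by $W^\perp$ and $W^\omega$. The identity $\langle vj,w\rangle=-b\,\omega(v,w)$ shows that $\omega$ is non-degenerate and that
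\begin{equation}\label{perp}
W^\omega=(Wj)^\perp .
\end{equation}

\begin{defn}
A subspace $W$ of $V$ or $V_\R$ is \emph{isotropic} if $\omega$ vanishes on it. It is \emph{Lorentzian} if the restriction of $\langle\ ,\ \rangle$ to $W$ is non-degenerate of signature $(\dim W-1,1)$. A \emph{vertex} is a line $vE\subset V$ with $\langle v,v\rangle=-2$.
\end{defn}

\noindent We regard vertices as negative lines in $V_\R$ whenever this is convenient.

\begin{lem}\label{lorentz}\leavevmode
\begin{enumerate}
\item If $W$ is Lorentzian, then so is $W^\omega$, and so is every subspace of $W$ containing a negative line.
\item An isotropic subspace containing a negative line is Lorentzian.
\item Let $W\subset V$ be Lorentzian of dimension at least $2$. Then the vertices contained in $W$ are dense in the set of negative lines of $W_\R$.
\end{enumerate}
\end{lem}

\begin{proof}\leavevmode
\begin{enumerate}
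\item The map $v\mapsto vj$ is conjugate-linear and multiplies $\langle v,v\rangle$ by $-b>0$. So $Wj$ is Lorentzian, and the first claim follows from~\eqref{perp}. The second holds because the orthogonal complement of a negative line in $W$ is positive definite.
\item If $W$ is isotropic and contains the negative line $z$, then $z\subset W\subset z^\omega$. Now apply (1).
\item The map $w\mapsto\langle w,w\rangle$ is a non-degenerate indefinite quadratic form over $\Q$ in at least four variables. By Meyer's theorem it represents $-2$. Projection from a rational point then shows that the rational points of the quadric $\langle w,w\rangle=-2$ are dense in its real points.\qedhere
\end{enumerate}
\end{proof}

\subsection{The groups $P$ and $H_A$}

\subsubsection{} Let $v_0=\eps-\eps'$, so that $\ell_0=v_0E$ is a vertex. Let $V_0$ be the orthogonal complement of $v_0$ for $h$. Let $T/\Q$ be the norm one torus of $E$. We embed it in $G$ by letting $x\in T$ send $v_0$ to $v_0x$ and act trivially on $V_0$. The stabiliser of $\ell_0$ in $G$ is
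\[
P=T\times \mathrm{U}(V_0,h).
\]
In particular, $T$ is central in $P$.

\subsubsection{} The letters $A,A'$ will always denote isotropic subspaces of $V_0$ of dimension $1$ or $2$. The spaces $L_A=\ell_0\oplus A$ are exactly the isotropic subspaces of $V$ of dimension $2$ or $3$ containing $\ell_0$. They are Lorentzian by Lemma~\ref{lorentz}.

Let $H_A/\Q$ be the unitary group of $(L_A,\langle\ ,\ \rangle)$. The $B$-span of $L_A$ is $L_A\oplus L_Aj=L_A\otimes_EB$. We embed $H_A$ in $G$ by extending its elements $B$-linearly to this span, and by the identity to its orthogonal complement. Then $T\subset H_A$. By Witt's theorem, $H_A(\Q)$ acts transitively on the vertices contained in $L_A$. If $g\in P(\Q)$ and $gA\subset A'$, then $gH_Ag^{-1}\subset H_{A'}$.

\section{A presentation of the group of rational points}

The aim of this section is to recover $G(\Q)$ from the subgroups $P(\Q)$ and $H_A(\Q)$.

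\subsection{The complex of isotropic subspaces}

Let $\cK$ be the simplicial complex whose simplices are the finite sets of vertices spanning an isotropic subspace. Thus a set of vertices is a simplex if and only if its members are pairwise orthogonal for $\omega$.

\begin{prop}\label{sc}
The complex $\cK$ is connected and simply connected.
\end{prop}

\noindent We divide the proof into three steps.

\subsubsection{Step 1: paths of length two}\label{step1}
Let $\ell,\ell'$ be vertices such that $\ell+\ell'$ is Lorentzian. By Lemma~\ref{lorentz}, the space $W=(\ell+\ell')^\omega$ is Lorentzian and contains a vertex $m$. We claim that the homotopy class of the path $(\ell,m,\ell')$ does not depend on $m$. We will denote it by $[\ell,\ell']$.

If $\omega(\ell,\ell')=0$, then $\{\ell,m,\ell'\}$ is a simplex, and the class is that of the path $(\ell,\ell')$. Assume that $\omega(\ell,\ell')\neq0$. Then $\omega$ is non-degenerate on $W$, and $\dim W=2n\geq 4$. Two adjacent vertices in $W$ span a simplex with $\ell$ and a simplex with $\ell'$, so they give homotopic paths. It therefore suffices to show that the vertices in $W$ span a connected subcomplex.

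Let $z$ be a negative line in $W_\R$. The space $z^\omega\cap W_\R$ contains $z$ and has dimension at least $3$, so it contains a negative line $z'\neq z$. For pairs of lines $(y,y')$ in $W_\R$ close to $(z,z')$, the space $(y+y')^\omega\cap W_\R$ has dimension $2n-2\geq 2$ and varies continuously. At $(z,z')$ it contains $z$. Hence it contains a negative line for all $(y,y')$ close enough to $(z,z')$.

Fix a vertex $m'\subset W$ close to $z'$. For every vertex $m\subset W$ close to $z$, Lemma~\ref{lorentz} shows that $(m+m')^\omega\cap W$ is Lorentzian and contains a vertex. So all the vertices in $W$ close to $z$ lie in the same component. The negative lines in $W_\R$ form a ball, in which the vertices are dense. The claim follows.

We note one consequence. If $\ell,\ell',\ell''$ are vertices with Lorentzian sum, we can use a single vertex $m\subset(\ell+\ell'+\ell'')^\omega$ for all three pairs. Hence
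\begin{equation}\label{cocycle}
[\ell,\ell'][\ell',\ell'']=[\ell,\ell'']\qquad\text{if }\ell+\ell'+\ell''\text{ is Lorentzian.}
\end{equation}

\subsubsection{Step 2: pentagons}\label{step2}
Let $\ell\neq\ell'$ be adjacent vertices. Let $\cU$ be the open set of negative lines $z\subset V_\R$ such that $\ell+z$ and $\ell'+z$ are Lorentzian planes. We claim that
\begin{equation}\label{pentagon}
[\ell,m][m,\ell']=[\ell,\ell']\qquad\text{for every vertex }m\in\cU .
\end{equation}

First we show that $\cU$ is connected. Choose generators $v,v'\in V_\R$ of $\ell,\ell'$ of norm $-1$. Computing Gram determinants, we see that $\cU$ is the image of
\[
\tilde\cU=\{w\in V_\R\mid \langle w,w\rangle=-1,\ |\langle v,w\rangle|>1,\ |\langle v',w\rangle|>1\}.
\]
Let $L=(\ell+\ell')_\R$. This is a Lorentzian plane, and $L^\perp$ has signature $(2n-1,1)$. The orthogonal projection to $L$ maps $\tilde\cU$ to
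\[
\{x\in L\mid |\langle v,x\rangle|>1,\ |\langle v',x\rangle|>1\},
\]
which is a product of two exteriors of discs. The fibre over $x$ is the set of vectors of norm $c=-1-\langle x,x\rangle$ in $L^\perp$. It is path connected, as is every level set of an indefinite complex Hermitian form. Finally, if $f_\pm\in L^\perp$ have norm $\pm1$, then
\[
x\mapsto x+f_+\sqrt{\max(c,0)}+f_-\sqrt{\max(-c,0)}
\]
is a continuous section. So $\tilde\cU$ and $\cU$ are connected.

Next, let $z=w\C\in\cU$. The projections $f,f'$ of $v,v'$ to $z^\perp$ are positive vectors. Since $z^\perp$ has a positive definite subspace of dimension $2n\geq4$, it contains a positive vector $y$ orthogonal to $f$ and $f'$. Scale $y$ so that $z_1=(w+y)\C$ is negative. Then $\ell+z+z_1$ has the orthogonal basis $w,f,y$, so it is Lorentzian of dimension $3$. The same is true of $\ell'+z+z_1$. These conditions are open in $(z,z_1)$. Fix a vertex $m_1$ close to $z_1$. For every vertex $m$ close to $z$, equation~\eqref{cocycle} gives
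\[
[\ell,m][m,\ell']=[\ell,m][m,m_1][m_1,m][m,\ell']=[\ell,m_1][m_1,\ell'].
\]
Thus the left hand side of~\eqref{pentagon} is constant on the vertices close to any given point of $\cU$. As $\cU$ is connected and the vertices are dense in it, the left hand side is independent of $m$. We may take for $m$ a third vertex in $\ell+\ell'$, and then~\eqref{pentagon} is a case of~\eqref{cocycle}.

\subsubsection{Step 3: arbitrary loops}
Let $\ell_1,\dots,\ell_k$ be any vertices, with generators $v_1,\dots,v_k$. The cone $\langle w,w\rangle=0$ is a real hypersurface in $V_\R$, so it is not contained in the union of the complex hyperplanes $v_i^\perp$. Choose a point of the cone outside this union. Every negative vector $w$ close to it satisfies $|\langle v_i,w\rangle|^2>\langle v_i,v_i\rangle\langle w,w\rangle$ for all $i$. By density, there is a vertex $m$ such that all the $\ell_i+m$ are Lorentzian planes.

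Step 1 now joins every $\ell_i$ to $m$, so $\cK$ is connected. Suppose that $(\ell_1,\dots,\ell_k)$ is an edge path with $\ell_k=\ell_1$. By Step 2, its class is
\[
[\ell_1,m][m,\ell_2][\ell_2,m]\cdots[\ell_{k-1},m][m,\ell_1],
\]
which is trivial. This proves Proposition~\ref{sc}.\qed

\subsection{The amalgam}

\begin{thm}\label{amalgam}
The group $G(\Q)$ is generated by $P(\Q)$ and the groups $H_A(\Q)$. Suppose that each of these groups acts on a set $\cY$, and that the following conditions hold.
\begin{enumerate}
\item For every $A$, the actions of $P(\Q)$ and $H_A(\Q)$ agree on $P(\Q)\cap H_A(\Q)$.
\item If $g\in P(\Q)$ and $gA\subset A'$, then $g(\gamma y)=(g\gamma g^{-1})(gy)$ for all $\gamma\in H_A(\Q)$ and $y\in\cY$. Here $g\gamma g^{-1}$ acts as an element of $H_{A'}(\Q)$.
\end{enumerate}
Then the actions extend to an action of $G(\Q)$.
\end{thm}

\begin{proof}
Let $\tilde G$ be the quotient of the free product of $P(\Q)$ and the $H_A(\Q)$ by the relations expressed in (1) and (2). We must show that $\tilde G\to G(\Q)$ is bijective. The image $\tilde P$ of $P(\Q)$ in $\tilde G$ maps isomorphically to the stabiliser of $\ell_0$ in $G(\Q)$. So it is enough to show that $g\tilde P\mapsto g\ell_0$ is a bijection from $\tilde G/\tilde P$ to the set of vertices.

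Let $\ell$ be a vertex with $\omega(\ell_0,\ell)=0$. Choose $A$ with $\ell\subset L_A$, choose $\gamma\in H_A(\Q)$ with $\gamma\ell_0=\ell$, and put $s(\ell)=\gamma\tilde P$. By (1), this does not depend on $\gamma$, and $s(\ell_0)=\tilde P$. If $\ell\neq\ell_0$ there is a smallest possible $A$, so (2) with $g=1$ shows that $s(\ell)$ does not depend on $A$. Relation (2) also gives $s(g\ell)=gs(\ell)$ for $g\in\tilde P$.

Now let $x=g\tilde P$ lie over the vertex $\ell$, and let $\ell'$ be a vertex with $\omega(\ell,\ell')=0$. The element
\[
\tau_{\ell'}(x)=g\,s(g^{-1}\ell')
\]
is well defined and lies over $\ell'$, and $\tau_\ell(x)=x$. We claim that $\tau_{\ell''}\tau_{\ell'}(x)=\tau_{\ell''}(x)$ whenever $\ell+\ell'+\ell''$ is isotropic. The construction is $\tilde G$-equivariant, so we may assume that $x=\tilde P$. Then the three vertices lie in a single $L_A$. Both sides have the form $\gamma\tilde P$ with $\gamma\in H_A(\Q)$ and $\gamma\ell_0=\ell''$, so both are equal to $s(\ell'')$.

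The maps $\tau$ therefore make the fibres of $\tilde G/\tilde P$ into a local system of sets on $\cK$. By Proposition~\ref{sc}, it has a unique flat section $S$ with $S(\ell_0)=\tilde P$. Let $g$ belong to $P(\Q)$ or to some $H_A(\Q)$. The flat section $\ell\mapsto gS(g^{-1}\ell)$ takes the value $g\tilde P=s(g\ell_0)=S(g\ell_0)$ at $g\ell_0$, so it is equal to $S$. Hence $S$ is $\tilde G$-equivariant. It is therefore surjective, and it is the required inverse.
\end{proof}

\section{Galois conjugation of finite covers}

In this section, we combine Theorem~\ref{amalgam} with the theory of canonical models to make automorphisms of $\C$ act on the category $\cC$.

\subsection{Unitary Shimura varieties}

\subsubsection{} Let $D_A$ be the ball of negative lines in $L_{A,\R}$. For $z\in D_A$ and $x\in T(\R)$, let $t_z(x)\in H_A(\R)$ act by $x$ on $z$ and trivially on its orthogonal complement in $L_{A,\R}$. If $z$ is a line defined over $E$, then $t_z:T\to H_A$ is defined over $\Q$. The map $t_{\ell_0}$ is our inclusion of $T$.

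The homomorphisms $\C^\times\to H_A(\R)$ given by $w\mapsto t_z(\bar w/w)$ make $(H_A,D_A)$ a Shimura datum of abelian type, with reflex field $E$. Put
\[
S_A=H_A(\Q)\backslash (D_A\times\Xi).
\]
As $K$ is neat, $H_A(\Q)$ acts freely and properly discontinuously on $D_A\times\Xi$. The space $S_A$ is the disjoint union, over $g\in H_A(\A_f)\backslash G(\A_f)/K$, of the Shimura varieties for $(H_A,D_A)$ of level $H_A(\A_f)\cap gKg^{-1}$.

\subsubsection{}\label{models} We equip each of these varieties with its canonical model over $E$. We need the following two properties, for which see~\cite{Del71,Del79} or~\cite[\S\S 12--14]{Mil05}.
\begin{enumerate}
\item Let $\sigma\in\Aut(\C/E)$, and let $a\in\A_{E,f}^\times$ correspond to $\sigma|_{E^{\mathrm{ab}}}$ under the Artin map, normalised as in~\cite{Mil05}. Then $\sigma[\ell,\xi]=[\ell,t_\ell(\bar a/a)\xi]$ for every negative line $\ell\subset L_A$ defined over $E$ and every $\xi\in\Xi$.
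\item If $g\in P(\Q)$ and $gA\subset A'$, then
\[
\mu_g:S_A\to S_{A'},\qquad [z,\xi]\mapsto[gz,g\xi],
\]
is an algebraic morphism defined over $E$.
\end{enumerate}
The first is the reciprocity law at special points. The second holds because, on each Shimura variety in $S_A$, the map $\mu_g$ is induced by a morphism of Shimura data followed by a Hecke translation.

\subsection{Framed covers}

\begin{defn}
Let $\pi:\cY\to\Xi$ be a map of sets with finite fibres. A \emph{cover of $S_A$ framed by $(\cY,\pi)$} is a finite \'etale cover $Y\to S_A$ over $\C$, together with a map $\iota:\cY\to Y(\C)$ which sends each $\cY_\xi$ bijectively onto the fibre over $[\ell_0,\xi]$.
\end{defn}

\noindent The image of $\iota$ meets every connected component of $Y$. So there is at most one isomorphism between two framed covers.

\begin{lem}\label{framed}\leavevmode
\begin{enumerate}
\item Actions of $H_A(\Q)$ on $\cY$ for which $\pi$ is equivariant correspond bijectively to isomorphism classes of covers of $S_A$ framed by $(\cY,\pi)$.
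\item For $\gamma\in P(\Q)\cap H_A(\Q)$ and $y\in\cY_\xi$, the point $\gamma y$ is the unique element of $\cY_{\gamma\xi}$ with $\iota(\gamma y)=\iota(y)$.
\item Let $g\in P(\Q)$ with $gA\subset A'$. Let $\cY$ and $\cY'$ carry actions of $H_A(\Q)$ and $H_{A'}(\Q)$ as in (1), with framed covers $(Y,\iota)$ and $(Y',\iota')$. Let $\varphi:\cY\to\cY'$ be a map lying over $g:\Xi\to\Xi$. Then the following are equivalent:
\begin{enumerate}
\item $\varphi(\gamma y)=(g\gamma g^{-1})\varphi(y)$ for all $\gamma\in H_A(\Q)$ and $y\in\cY$;
\item there is a morphism $\tilde\mu:Y\to Y'$ over $\mu_g$ with $\tilde\mu\circ\iota=\iota'\circ\varphi$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
By the Riemann existence theorem~\cite[XII.5.1]{SGA1}, we may work with topological covers. An action gives the cover $Y=H_A(\Q)\backslash(D_A\times\cY)$, with $\iota(y)=[\ell_0,y]$. Conversely, take a framed cover. Since $D_A$ is simply connected, the framing identifies its pullback to $D_A\times\Xi$ with $D_A\times\cY$. The action of $H_A(\Q)$ on this pullback gives an action on its set $\cY$ of connected components. These constructions are mutually inverse, which proves (1). Part (2) holds because $\gamma\ell_0=\ell_0$.

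If (a) holds, we take $\tilde\mu[z,y]=[gz,\varphi(y)]$. Conversely, a morphism $\tilde\mu$ as in (b) induces a continuous map of pullbacks $D_A\times\cY\to D_{A'}\times\cY'$. This map is equivariant for $\gamma\mapsto g\gamma g^{-1}$, and it sends $(\ell_0,y)$ to $(\ell_0,\varphi(y))$. Passing to connected components gives (a).
\end{proof}

\subsection{The Galois action}

\subsubsection{}\label{sigma} Fix $e\in T(\A_f)$, that is, a finite idele of $E$ with $e\bar e=1$. Choose $\sigma\in\Aut(\C/E)$ corresponding to the idele $a=\bar e$ under the Artin map. As $a$ has norm one, \emph{$\sigma$ fixes all roots of unity}. Put
\[
r=t_{\ell_0}(e^2)\in G(\A_f).
\]
This element commutes with $P(\Q)$. By \S\ref{models}, we have $\sigma[\ell_0,\xi]=[\ell_0,r\xi]$ in every $S_A$.

A finite \'etale cover $Y\to S_A$ has a conjugate $Y^\sigma=Y\times_{\C,\sigma}\C$, which is again a cover of $S_A$. There is a bijection $\sigma:Y(\C)\to Y^\sigma(\C)$ lying over the action of $\sigma$ on $S_A(\C)$. So if $(Y,\iota)$ is framed by $(\cY,\pi)$, then $(Y^\sigma,\sigma\circ\iota)$ is framed by $(\cY,r\circ\pi)$.

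For $\cY\in\cC$, we denote by $Y_A$ the framed cover of $S_A$ attached to the action of $H_A(\Q)$ on $\cY$.

\begin{thm}\label{galois}
There is an equivalence $\cY\mapsto\cY^\sigma$ from $\cC$ to itself with the following property. For every $A$, the cover of $S_A$ attached to $\cY^\sigma$ is isomorphic to $Y_A^\sigma$, naturally in $\cY$.
\end{thm}

\begin{proof}
Let $\cY^\sigma$ be the set $\cY$, equipped with the map $r\circ\pi$ to $\Xi$. We let $P(\Q)$ act on it as it does on $\cY$. The map $r\circ\pi$ is equivariant for this action, because $r$ commutes with $P(\Q)$. We let $H_A(\Q)$ act through the action attached to the framed cover $(Y_A^\sigma,\sigma\circ\iota)$.

Let us check the conditions of Theorem~\ref{amalgam}. Let $\gamma\in P(\Q)\cap H_A(\Q)$ and $y\in\cY$. The point $\gamma y$, formed with the original action, lies over $\gamma r\pi(y)$ in $\cY^\sigma$ and satisfies $\sigma\iota(\gamma y)=\sigma\iota(y)$. By Lemma~\ref{framed}(2), it is also the image of $y$ under the new action of $\gamma\in H_A(\Q)$. This is condition (1).

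Now let $g\in P(\Q)$ with $gA\subset A'$, and let $\varphi$ be the action of $g$ on $\cY$. Lemma~\ref{framed}(3), applied to the original actions, gives $\tilde\mu:Y_A\to Y_{A'}$ over $\mu_g$ with $\tilde\mu\circ\iota=\iota'\circ\varphi$. Since $\mu_g$ is defined over $E$, the conjugate $\tilde\mu^\sigma:Y_A^\sigma\to Y_{A'}^\sigma$ also lies over $\mu_g$. It satisfies $\tilde\mu^\sigma\circ\sigma\iota=\sigma\iota'\circ\varphi$. Applying Lemma~\ref{framed}(3) in the other direction gives condition (2).

The actions therefore extend to $G(\Q)$, and $\cY^\sigma$ is an object of $\cC$. The same argument with $g=1$ and $A=A'$ shows that a morphism $\cY\to\cY'$ in $\cC$ is, as a map of sets, also a morphism $\cY^\sigma\to\cY'^{\sigma}$. We obtain a functor, and the same construction for $(e^{-1},\sigma^{-1})$ gives its inverse. The last assertion holds by construction.
\end{proof}

\section{Conjugacy classes of transvections}\label{sec:transv}

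We now compute the Galois action at a cusp in two ways and deduce Theorem~\ref{thm:A}.

\subsection{The Galois action at a cusp}

\subsubsection{} Write $E=\Q(\delta)$, where $\bar\delta=-\delta$ and $\delta$ has positive imaginary part. For $c\in\Q$, let $u_c\in G(\Q)$ be the transvection
\[
u_c(v)=v+\eps\, c\delta\, h(\eps,v).
\]
Let $\lambda:B^\times\to G$ be the homomorphism of algebraic groups given by
\[
\lambda(\beta)\eps=\eps\beta,\qquad \lambda(\beta)\eps'=\eps'\bar\beta^{-1},\qquad\lambda(\beta)w_i=w_i .
\]
We have $j\delta\bar j=b\delta$ and $j^{-1}ej=e^{-1}$ for $e\in T(\A_f)$. Hence
\begin{equation}\label{flip}
\lambda(j)u_c\lambda(j)^{-1}=u_{bc},\qquad \lambda(j)^{-1}\lambda(e)\lambda(j)=\lambda(e^{-1}).
\end{equation}

\subsubsection{} Take $A=(\eps+\eps')E$, so that $L_A=\eps E\oplus\eps'E$. In the basis $(\eps\delta,\eps')$, the derived group of $H_A$ is $\SL_2/\Q$, and $u_c=\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$. The map $\tau\mapsto(\eps\delta\tau+\eps')\C$ identifies the upper half-plane with $D_A$. For $e\in T(\A_f)$, the element $\lambda(e)$ is the scalar $e$ in the centre of $H_A(\A_f)$.

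\begin{prop}\label{cusp}
Let $e$ and $\sigma$ be as in \S\ref{sigma}, and let $\xi\in\Xi$. There are an integer $M\geq1$ and bijections
\[
\theta_\xi:F_\xi(\cY)\to F_{\lambda(e)\xi}(\cY^\sigma),
\]
natural in $\cY\in\cC$, such that $u_M$ fixes $\xi$ and $\lambda(e)\xi$ and commutes with $\theta_\xi$.
\end{prop}

\begin{proof}
Choose $M\geq3$ such that the principal congruence subgroup $K(M)\subset\SL_2(\hat\Z)$ fixes $\xi$. It then fixes $\xi'=\lambda(e)\xi$ as well. Consider the modular curve
\[
C=\Gamma(M)\backslash D_A=\SL_2(\Q)\backslash D_A\times\SL_2(\A_f)/K(M),
\]
with its usual model over $\Q(\zeta_M)$. Define a morphism $f_\xi:C\to S_A$ by $[z,g]\mapsto[z,g\xi]$, and define $f_{\xi'}$ similarly. We claim that
\begin{equation}\label{intertwine}
\sigma\circ f_\xi=f_{\xi'}\circ\sigma .
\end{equation}

It suffices to check this at the points $[\ell,1]$, for $\ell\subset L_A$ a negative line defined over $E$, as these are Zariski dense. Let $q_\ell:E^\times\to\GL_2(\Q)$ be the embedding for which $q_\ell(w)$ acts by $\bar w$ on $\ell$ and by $w$ on $\ell^\perp\cap L_A$. This is the special point of the Shimura datum for $\GL_2$ attached to $\ell$. Since $\sigma$ corresponds to the idele $\bar e$, the reciprocity law on the modular curve reads $\sigma[\ell,1]=[\ell,q_\ell(\bar e)]$, with $q_\ell(\bar e)\in\SL_2(\A_f)$. Comparing eigenvalues on $\ell$ and on its complement, we find $t_\ell(e^2)=q_\ell(\bar e)\lambda(e)$. Therefore
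\[
\sigma f_\xi[\ell,1]=[\ell,t_\ell(e^2)\xi]=[\ell,q_\ell(\bar e)\xi']=f_{\xi'}\sigma[\ell,1],
\]
which proves~\eqref{intertwine}.

The pullback $f_\xi^*Y_A$ is the cover of $C$ attached to the $\Gamma(M)$-set $F_\xi(\cY)$. By Theorem~\ref{galois}, $f_{\xi'}^*Y_A^\sigma$ is the cover attached to the $\Gamma(M)$-set $F_{\xi'}(\cY^\sigma)$. By~\eqref{intertwine}, the second cover is the conjugate of the first by $\sigma$.

We conclude with the usual argument at a tangential base point, cf.~\cite[\S 15]{Del89}. Let $\Omega=\bigcup_k\C((q^{1/k}))$, where $q=\exp(2\pi i\tau)$. Expansion at the cusp $\infty$ defines a point $\eta\in C(\Omega)$. The functions on $C$ defined over $\Q(\zeta_M)$ have expansions in $\Q(\zeta_M)((q^{1/M}))$~\cite[\S 6.2]{Shi71}. So $\eta$ is fixed by $\sigma$, acting on the coefficients of $\Omega$. Hence $\sigma$ gives a natural bijection between the fibres at $\eta$ of any cover of $C$ and of its conjugate.

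For the cover attached to a finite $\Gamma(M)$-set, Puiseux expansion identifies the fibre at $\eta$ with that set. Under this identification, $u_M$ acts through the automorphism of $\Omega$ induced by translation of $\tau$ by $\pm M$, with a fixed sign. This automorphism multiplies each $q^{1/k}$ by a root of unity, so it commutes with $\sigma$. We obtain the required bijection $\theta_\xi$.
\end{proof}

\subsection{Conjugacy in the profinite completion}

For each $e\in T(\A_f)$, use strong approximation to choose $\gamma_e\in G(\Q)$ with
\[
\gamma_e\xi_0=\lambda(e^2)\xi_0 .
\]
If $u_c\in\Gamma_K$, then $u_c$ fixes $\lambda(e^2)\xi_0$, so $\gamma_e^{-1}u_c\gamma_e\in\Gamma_K$.

\begin{prop}\label{classes}\leavevmode
\begin{enumerate}
\item Let $e\in T(\A_f)$. For every sufficiently divisible integer $c\geq 1$, the elements $u_c$ and $\gamma_e^{-1}u_c\gamma_e$ are conjugate in $\hat\Gamma_K$.
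\item Let $e_1,e_2\in T(\A_f)$, and let $c\neq0$ with $u_c\in\Gamma_K$. If $\gamma_{e_1}^{-1}u_c\gamma_{e_1}$ and $\gamma_{e_2}^{-1}u_c\gamma_{e_2}$ are conjugate in $\Gamma_K$, then $e_1^2$ and $e_2^2$ have the same image in the class group of $E$.
\end{enumerate}
\end{prop}

\begin{proof}\leavevmode
\begin{enumerate}
\item Let $\xi\in\Xi$. Using Proposition~\ref{cusp} and the second relation in~\eqref{flip}, form the composite
\begin{multline*}
F_{\lambda(e)\xi}(\cY^\sigma)\xrightarrow{\ \theta_\xi^{-1}\ }F_\xi(\cY)\xrightarrow{\ \lambda(j)\ }F_{\lambda(j)\xi}(\cY)\\
\xrightarrow{\ \theta_{\lambda(j)\xi}\ }F_{\lambda(e)\lambda(j)\xi}(\cY^\sigma)\xrightarrow{\ \lambda(j)^{-1}\ }F_{\lambda(e^{-1})\xi}(\cY^\sigma).
\end{multline*}
It is natural in $\cY$. Let $c$ be sufficiently divisible. The first map commutes with $u_c$, the second carries $u_c$ to $u_{bc}$, the third commutes with $u_{bc}$, and the fourth carries $u_{bc}$ back to $u_c$. Since $\cY\mapsto\cY^\sigma$ is an equivalence, we obtain an isomorphism of functors $F_{\lambda(e)\xi}\simeq F_{\lambda(e^{-1})\xi}$ which commutes with $u_c$.

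Take $\xi=\lambda(e)\xi_0$. We get an isomorphism $F_{\gamma_e\xi_0}\simeq F_{\xi_0}$ commuting with $u_c$. Its composite with $\gamma_e:F_{\xi_0}\simeq F_{\gamma_e\xi_0}$ is an automorphism of $F_{\xi_0}$ which carries $\gamma_e^{-1}u_c\gamma_e$ to $u_c$. Now apply~\eqref{autF}.

\item By assumption, there is $g\in G(\Q)$ which commutes with $u_c$ and satisfies $g\gamma_{e_1}\xi_0=\gamma_{e_2}\xi_0$. Thus
\[
k=\lambda(e_2^{-2})\,g\,\lambda(e_1^2)\in K .
\]
The image of $u_c-1$ is $\eps B$, so $g\eps=\eps\beta$ for some $\beta\in B^\times$. The equality $gu_cg^{-1}=u_c$ gives $\beta\delta\bar\beta=\delta$. Taking reduced norms, we get $\beta\bar\beta=1$, as $B$ is definite. So $\beta$ commutes with $\delta$ and lies in $E$. It follows that $k\eps=\eps x$, where $x=e_2^{-2}\beta e_1^2\in\A_{E,f}^\times$. As $K$ is compact, the positive and negative powers of $x$ are bounded. Hence $x$ is a unit at every finite place, and the claim follows.\qedhere
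\end{enumerate}
\end{proof}

\begin{thm}\label{main}
Let $\Gamma$ be a group which has a finite index subgroup in common with $\Gamma_K$. For every $N\geq1$, this subgroup contains $N$ transvections which are pairwise non-conjugate in $\Gamma$ and are all conjugate in $\hat\Gamma$.
\end{thm}

\begin{proof}
Inside the common subgroup, choose a finite index subgroup $\Gamma_0$ which is normal in $\Gamma_K$. By Dirichlet's theorem, there are infinitely many primes $d\equiv3\pmod 8$ such that every prime ramified in $B$ is inert in $E=\Q(\sqrt{-d})$. Such a field embeds in $B$. Its class number $h_E$ is odd by genus theory, and tends to infinity with $d$ by Heilbronn's theorem. Choose $E$ with $h_E\geq N[\Gamma:\Gamma_0]$.

If $a$ is a finite idele of $E$ and $e=a/\bar a$, then the ideal class of $e^2$ is the fourth power of that of $a$. As $h_E$ is odd, every ideal class is the class of $e^2$ for some $e\in T(\A_f)$. Choose one $e$ for each class, and let $c$ be sufficiently divisible. By Proposition~\ref{classes}, we obtain $h_E$ transvections $\gamma_e^{-1}u_c\gamma_e\in\Gamma_0$ which are pairwise non-conjugate in $\Gamma_K$, and which are all conjugate in $\hat\Gamma_K$ to $u_c\in\Gamma_0$.

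We have $\hat\Gamma_K=\Gamma_K\hat\Gamma_0$. After replacing each transvection by a $\Gamma_K$-conjugate, we may therefore assume that they are all conjugate in $\hat\Gamma_0\subset\hat\Gamma$. They are still pairwise non-conjugate in $\Gamma_0$. A conjugacy class of $\Gamma$ is a union of at most $[\Gamma:\Gamma_0]$ orbits under conjugation by $\Gamma_0$. So our transvections represent at least $N$ conjugacy classes of $\Gamma$.
\end{proof}

In view of \S\ref{defG}, this proves Theorem~\ref{thm:A}.

\section{The congruence kernel in the case of prime discriminant}

In this section, we assume that $B$ is ramified exactly at $\infty$ and at one prime $p$. Together with Theorem~\ref{main}, the following result gives Theorem~\ref{thm:B}.

\subsection{A torsor over a supersingular abelian variety}

\begin{thm}\label{csp}
For every arithmetic subgroup $\Gamma\subset G(\Q)$, the kernel of $\hat\Gamma\to G(\A_f)$ is infinite.
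\end{thm}

\noindent It is enough to prove this for one arithmetic subgroup. We will use the group $\Lambda$ constructed in \S\ref{torsor}.

\subsubsection{} Let $k=\bar\F_p$, and let $\cE/k$ be a supersingular elliptic curve. By Deuring's theorem, $R=\mathrm{End}(\cE)$ is a maximal order in $B$, and the dual isogeny corresponds to the main involution. The arithmetic group $\Lambda_0=G(\Q)\cap\GL_{n+1}(R)$ acts on $\cA=\cE^{n+1}$. We write points of $\cA$ as $(x,y,z_1,\dots,z_{n-1})$, in accordance with \S\ref{defG}. Every point of $\cA(k)$ has finite order prime to $p$.

Let $\cO(0)$ be the line bundle on $\cE$ attached to the origin, and let
\[
\cP=(x+y)^*\cO(0)\otimes x^*\cO(0)^{-1}\otimes y^*\cO(0)^{-1}
\]
be the Poincar\'e bundle on $\cE^2$. Consider the symmetric line bundle
\[
\cL=\cP\boxtimes\cO(0)\boxtimes\dots\boxtimes\cO(0)
\]
on $\cA$. The product polarisation identifies the N\'eron--Severi group of $\cA$ with the Hermitian matrices over $R$, cf.~\cite[\S\S 20--21]{Mum70}. The class of $\cL$ is the matrix of $h$, so it is fixed by $\Lambda_0$. Let $Z\subset\cA$ be the divisor $x=0$.

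\begin{lem}\label{cohom}
We have $H^0(\cA,\cL)=H^0(\cA,\cL(Z))=0$. The boundary map
\[
H^0(Z,\cL(Z)|_Z)\to H^1(\cA,\cL)
\]
is an isomorphism of one-dimensional spaces. A generator of its source has divisor $\sum_i\{z_i=0\}$.
\end{lem}

\begin{proof}
For $x\neq0$, the restriction of $\cP$ to $\{x\}\times\cE$ is non-trivial of degree zero. So $\cP$, $\cP^{-1}$, $\cL$ and $\cL(Z)$ have no non-zero sections. By Serre duality, $H^2(\cE^2,\cP)=0$. As $\chi(\cP)=-1$, the space $H^1(\cE^2,\cP)$ is a line. By the K\"unneth formula, so is $H^1(\cA,\cL)$.

The restriction $\cL(Z)|_Z$ is isomorphic to $\cO_\cE\boxtimes\cO(0)\boxtimes\dots\boxtimes\cO(0)$. Its sections form a line, with the stated divisor. The boundary map is injective because $H^0(\cA,\cL(Z))=0$.
\end{proof}

\subsubsection{}\label{torsor} The symmetric line bundles algebraically equivalent to $\cL$ form a torsor under the finite group $\cA^\vee[2](k)$. So a finite index subgroup of $\Lambda_0$ preserves the isomorphism class of $\cL$. This subgroup acts on $\cL$, through the unique lifts which are trivial on the fibre at the origin. Let $\Lambda$ be the kernel of its action on the line $H^1(\cA,\cL)$. Arithmetic groups are finitely generated and $k^\times$ is a torsion group, so $\Lambda$ has finite index in $\Lambda_0$.

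Let $\cT\to\cA$ be the torsor under the additive group of $\cL$ attached to a generator of $H^1(\cA,\cL)$. It has no non-trivial automorphisms, since $H^0(\cA,\cL)=0$. Hence the action of $\Lambda$ on $(\cA,\cL)$ lifts uniquely to $\cT$. As $\Lambda$ is finitely generated, these actions are defined over a finite field. So the orbits of $\Lambda$ on the $k$-points of $\cA$, $\cL$ and $\cT$ are finite, and $\hat\Lambda$ acts on these sets with open stabilisers.

By Lemma~\ref{cohom}, the $\cL(Z)$-torsor induced by $\cT$ is trivial and has a unique section. In other words, $\cT$ has a unique rational section $s$ which is regular outside $Z$ and has at most a simple pole along $Z$. Its polar part is a generator of $H^0(Z,\cL(Z)|_Z)$, because $\cT$ is non-trivial. By uniqueness, $s$ is invariant under the stabiliser of $Z$ in $\Lambda$.

\subsection{The action of a unipotent element}

\subsubsection{} Choose $\kappa\in R$ with $\kappa+\bar\kappa=1$. This is possible because $R$ is maximal. The map
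\[
\nu_0:(x,y,z_1,z_2,\dots)\mapsto(x,\ y-z_1-\kappa x,\ z_1+x,\ z_2,\dots)
\]
preserves $h$, and it is an element of $\Lambda_0$ with $(\nu_0-1)^3=0$.

Some power of $\nu_0$ with exponent prime to $p$ preserves the isomorphism class of $\cL$. Indeed, if $p=2$ then $\cA^\vee[2](k)=0$. If $p\neq2$, then $\nu_0^4$ acts trivially on $\cA^\vee[2](k)$, so $\nu_0^8$ acts trivially on any torsor under this group. Moreover, $k^\times$ has no $p$-torsion. So there is an integer $d$ prime to $p$ with $\nu=\nu_0^d\in\Lambda$. For some $\kappa'\in R$, we have
\[
\nu(x,y,z_1,z_2,\dots)=(x,\ y-dz_1-\kappa'x,\ z_1+dx,\ z_2,\dots).
\]
The element $\nu$ preserves $Z$, and hence $s$. It fixes pointwise the abelian subvariety $W=\{x=z_1=0\}$. Let $W^\circ\subset W$ be the dense open subset where $z_i\neq0$ for all $i\geq2$.

\begin{lem}\label{translation}
For $Q\in W^\circ(k)$, the element $\nu$ acts on the fibre $\cT_Q$ by a non-zero translation.
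\end{lem}

\begin{proof}
The element $\nu$ acts on $\cL|_W$ by a constant, which is $1$ because $W$ contains the origin. So it acts on $\cT_Q$ by a translation. Suppose that this translation is zero.

Near $Q$, choose a regular section $s_0$ of $\cT$ and a generator $l$ of $\cL$. Let $\varpi$ be the pullback by $x$ of a local parameter at the origin of $\cE$. Write
\[
s=s_0+\frac{f}{\varpi}\,l,\qquad \nu^*l=\alpha l,\qquad \nu^*s_0=s_0+\beta l,
\]
with $f,\alpha,\beta$ regular at $Q$. We have $\alpha(Q)=1$, and $\beta(Q)=0$ by assumption. By Lemma~\ref{cohom}, $f|_Z$ is a local equation for $W$ in $Z$. Since $\nu^*s=s$ and $\nu^*\varpi=\varpi$, we get
\[
f=\alpha\cdot(f\circ\nu)+\beta\varpi .
\]
The functions $f$, $\beta$ and $\varpi$ vanish at $Q$. So $f$ and $f\circ\nu$ have the same differential at $Q$.

Let $\partial$ be a non-zero tangent vector at $Q$ in the direction of $x$. Then $\nu_*\partial-\partial$ is tangent to $Z$. Its component in the direction of $z_1$ is non-zero, as $p\nmid d$, so it is not tangent to $W$. The differential of $f$ does not vanish on such a vector, which is a contradiction.
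\end{proof}

\subsection{Proof of Theorem~\ref{csp}}

\subsubsection{Step 1: points attached to many cusps}
Let $N\geq1$. The orbit of the quaternionic line $\eps'B$ under $\Lambda$ is infinite, since $\Lambda$ contains $u_c$ for some $c\neq0$. Choose $g_1,\dots,g_N\in\Lambda$ such that the lines $g_i\eps'B$ are distinct.

We claim that $g_iW\not\subset g_mZ$ for $i\neq m$. Put $g=g_i^{-1}g_m$, and let $(a,a',c_1,\dots,c_{n-1})\in R^{n+1}$ be the coordinates of $g\eps'$. As $x=h(\eps',\cdot)$, the divisor $gZ$ is the kernel of the homomorphism
\[
\bar ay+\bar a'x+\bar c_1z_1+\dots+\bar c_{n-1}z_{n-1}:\cA\to\cE .
\]
If it contained $W$, we would have $a=c_2=\dots=c_{n-1}=0$. Then $h(g\eps',g\eps')=0$ would force $c_1=0$, so that $g\eps'\in\eps'B$. This is excluded.

Since $W$ is irreducible, we can therefore choose points
\[
Q_i\in g_iW^\circ(k),\qquad Q_i\notin g_mZ\ \text{ for }m\neq i .
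\]
Put $\nu_i=g_i\nu g_i^{-1}$. By Lemma~\ref{translation}, $\nu_i$ acts on $\cT_{Q_i}$ by a non-zero translation. It preserves the section $g_is$, which is regular at $Q_m$ for $m\neq i$.

\subsubsection{Step 2: counting generators}
Suppose that $\hat\Lambda\to G(\A_f)$ has finite kernel. Let $\Pi\subset\hat\Lambda$ be the preimage of the factor $G(\Q_p)$. It is an extension of a compact subgroup of $G(\Q_p)$ by a finite group. Compact $p$-adic analytic groups have finite rank~\cite[Chapter 8]{DDMS99}. So there is an integer $N_0$ such that every closed subgroup of $\Pi$ is topologically generated by $N_0$ elements. Apply Step 1 with $N>N_0$.

The points of $\cA(k)$ have order prime to $p$, so $\Pi$ fixes all of them. Let $\Pi'\subset\Pi$ be the open subgroup which acts trivially on the lines $\cL_{Q_1},\dots,\cL_{Q_N}$. It acts on each $\cT_{Q_i}$ by translations. This gives a homomorphism with open kernel
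\[
\psi:\Pi'\to\bigoplus_{i=1}^N\cL_{Q_i}.
\]

Let $\tilde\nu_i$ be the pro-$p$ component of $\nu_i$ in the procyclic subgroup of $\hat\Lambda$ which it generates. For a prime $p'\neq p$, the unipotent element $\nu_i$ generates a pro-$p'$ subgroup of $G(\Q_{p'})$, so $\tilde\nu_i$ has trivial image there. Hence $\tilde\nu_i\in\Pi$. As $k^\times$ has no $p$-torsion, we even have $\tilde\nu_i\in\Pi'$.

The action of $\nu_i$ on $\cT_{Q_i}$ has order $p$, so $\tilde\nu_i$ acts there by the same non-zero translation. For $m\neq i$, the element $\tilde\nu_i$ fixes $Q_m$ and preserves the graph of $g_is$. So it fixes a point of $\cT_{Q_m}$, and acts trivially on this fibre.

Thus $\psi(\tilde\nu_i)$ is a non-zero element of the $i$-th summand. The image of $\psi$ is therefore an $\F_p$-vector space of dimension at least $N$. This contradicts the fact that $\Pi'$ is topologically generated by $N_0<N$ elements, and Theorem~\ref{csp} follows.\qed

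\end{document}
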